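# WEIL–PETERSSON POSITIVE CURVES, HITCHIN'S EQUATIONS, AND MINIMAL DISCS IN HIGHER RANK SYMMETRIC SPACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a Weil–Petersson theory for positive curves in the flag manifold of an arbitrary split real semisimple Lie group $G$. We call such a curve Weil–Petersson when the logarithms of its speeds along the simple roots lie in $H^{1/2}$. We show that harmonic extension identifies the space of these curves, homeomorphically, with the Hilbert space of square-integrable holomorphic differentials in Hitchin's base. We then solve the asymptotic Plateau problem for this class: a positive circle is Weil–Petersson if and only if it bounds a Hitchin minimal disc of finite renormalized area in the symmetric space of $G$. In every rank at least $3$, this disc can fail to be unique.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Square-integrable frames. 4. Harmonic extensions. 5. Renormalized energy. 6. Minimal discs.

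## 1. Introduction

The *Weil–Petersson class* of circle homeomorphisms [Cui00, TT06] is the Hilbert part of universal Teichmüller space. Shen [She18] showed that it consists of the absolutely continuous $\varphi$ with $\log\varphi'\in H^{1/2}$, and Bishop [Bis25] characterized it by minimal surfaces of finite renormalized area in hyperbolic $3$-space. Two further characterizations appeared this year. Diaf–Moriani–Smaï–Smith–Trebeschi [DMSST26] used maximal surfaces in anti-de Sitter space, or equivalently minimal lagrangian discs in $\mathbf H^2\times\mathbf H^2$. Diaf–Marković–Mesbah [DMM26] used harmonic extensions.

These last two results concern the groups $\mathrm{PGL}_2\times\mathrm{PGL}_2$ and $\mathrm{PGL}_2$. In higher Teichmüller theory, circle homeomorphisms are replaced by the positive curves of Fock–Goncharov [FG06], and quadratic differentials by the differentials of Hitchin [Hit92]. In this paper we identify the Weil–Petersson class in that setting and prove both characterizations for every split group.

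### 1.1. Weil–Petersson positive curves

Let $\mathfrak g$ be a split real semisimple Lie algebra of rank $r$, and let $G$ be the group of real points of its adjoint group. Let $\mathbf X=G/K$ be the symmetric space, with base point $o$ and the metric given by the Killing form. Let $B_\pm=MAN_\pm$ be opposite Borel subgroups, write $N:=N_+$, and let $\mathcal F$ be the flag manifold. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, with root vectors $E_1,\dots,E_r$ normalized as in Section 2.3.

Let $\dot H^{1/2}$ be the space of real functions on $\mathbf R$ with
$$\|u\|^2:=\iint\frac{|u(s)-u(t)|^2}{|s-t|^2}\,ds\,dt<\infty .$$
For $u\in(\dot H^{1/2})^r$, define $n_u:\mathbf R\to N$ and $\xi_u:\mathbf{RP}^1\to\mathcal F$ by
$$n_u^{-1}n_u'=\sum_i e^{u_i}E_i,\qquad n_u(0)=1,\qquad \xi_u(x):=n_u(x)B_-,\qquad \xi_u(\infty):=B_+ .$$
We also write $\varphi_i(x):=\int_0^xe^{u_i}$.

**Definition 1.1.1.** A curve $\mathbf{RP}^1\to\mathcal F$ is *Weil–Petersson* if it equals $g\xi_u$ for some $g\in G$ and $u\in(\dot H^{1/2})^r$. Its image is a *Weil–Petersson circle*.

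These curves are positive (Lemma 2.2.1). An element of $G$ carrying $\xi_u$ to $\xi_{u'}$ fixes $B_\pm$, and so changes $u$ only by constants. The Weil–Petersson curves modulo $G$ are thus parametrized by the Hilbert space $(\dot H^{1/2}/\mathbf R)^r$.

*Remark* 1.1.2. For $\mathrm{PGL}_2$ this is Shen's condition, written on the line [ST20]. For $\mathrm{PGL}_2\times\mathrm{PGL}_2$, the Weil–Petersson circles are the graphs of Weil–Petersson homeomorphisms. For $\mathrm{PGL}_3$, they are the curves of tangent flags to graphs of convex functions $h$ with $\log h''\in\dot H^{1/2}$.

### 1.2. Harmonic extensions

Let $\mathbf H=\{z=x+iy : y>0\}$ be the hyperbolic plane. A statement holds *at infinity* if it holds as $z$ leaves every compact subset of $\mathbf H$. Define $b_u(z)\in A$ and $\beta_u(z)\in\mathbf X$ by
$$\alpha_i(\log b_u(z))=\log\big(\varphi_i(x+y)-\varphi_i(x)\big),\qquad \beta_u(z):=n_u(x)\,b_u(z)\cdot o .$$
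The map $\beta_0$ is the totally geodesic *Fuchsian plane*.

A map $f:\mathbf H\to\mathbf X$ has *boundary* $\xi$ if it converges to the flag $\xi(x)$ along geodesic rays ending at $x$, for every $x\in\mathbf{RP}^1$. Here $k\exp(H)\cdot o$ converges to a flag $P$ if all $\alpha_i(H)\to+\infty$ and $kB_+\to P$. A Lipschitz map at bounded distance from $\beta_u$ has boundary $\xi_u$.

Let $m_1,\dots,m_r$ be the exponents of $\mathfrak g$. Every harmonic map $f:\mathbf H\to\mathbf X$ has holomorphic *differentials* $q=(q_1,\dots,q_r)$, of degrees $m_j+1$. Let $\mathcal A^2$ be the Hilbert space of tuples that are square-integrable for the hyperbolic metric.

We call $f$ a *Hitchin map* if its Higgs bundle lies in the Hitchin section and its harmonic metric weakly dominates the Fuchsian one, in the sense of Li–Mochizuki [LM23] (Definition 2.4.1). No bound on $q$ is assumed. The energy density $e(f)=\frac12|df|^2$ of a Hitchin map is at least the constant $e_0:=e(\beta_0)$. We define its *renormalized energy* by
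$$\mathcal E(f):=\int_{\mathbf H}\big(e(f)-e_0\big)\,d\mathrm{Area}\in[0,\infty].$$

**Theorem A.**

1. *For every $u\in(\dot H^{1/2})^r$ there is a unique harmonic map $f_u:\mathbf H\to\mathbf X$ with $d(f_u,\beta_u)\to0$ at infinity.*
2. *Sending $u$ to the differentials of $f_u$ defines a homeomorphism $(\dot H^{1/2}/\mathbf R)^r\to\mathcal A^2$.*
3. *The maps $gf_u$, with $g\in G$, are exactly the Hitchin maps of finite renormalized energy.*

*Remark* 1.2.1. The construction of Section 4.1 is equivariant under $\mathrm{PSL}(2,\mathbf R)$. Theorem A therefore shows that Definition 1.1.1 is invariant under Möbius reparametrization.

### 1.3. Minimal discs

A *Hitchin minimal disc* is a conformal Hitchin map. It is a minimal immersion. Its *renormalized area* is $\mathcal E(f)$, the integral of the difference between its area form and $e_0$ times its Poincaré area form. A *positive circle* is the image of a continuous positive curve, and a disc *bounds* the image of its boundary.

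**Theorem B.** *A positive circle in $\mathcal F$ is Weil–Petersson if and only if it bounds a Hitchin minimal disc of finite renormalized area. Every such disc satisfies $\int\|\mathrm{I\!I}\|^2\,d\mathrm{Area}<\infty$. The disc can be chosen to minimize area among all immersions that agree with it outside a compact set.*

For $\mathrm{PGL}_2\times\mathrm{PGL}_2$, the discs of Theorem B are graphs of minimal lagrangian diffeomorphisms. By the Gauss equation, $\mathcal E$ is then a constant multiple of the renormalized area of the associated maximal surface. Theorem B thus contains a form of the characterization of [DMSST26], with a proof that uses neither beta numbers nor anti-de Sitter geometry.

In that case the disc is unique [BS10]. This does not persist in higher rank.

**Theorem C.** *If $r\geq3$, then some Weil–Petersson circle bounds two Hitchin minimal discs with different finite renormalized areas.*

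We do not address uniqueness for the simple groups of rank $2$.

### 1.4. Other related work

For $\mathrm{PGL}_2$, Theorem A is essentially the result of [DMM26], which builds on [Wan92, Mar17]; see also [MY26].

For $\mathrm{PGL}_n$, Riestenberg–Smillie [RS25] construct harmonic extensions of quasisymmetric positive curves, and Li–Mochizuki [LM23] construct harmonic maps from bounded differentials. Riestenberg–Smillie raise the question of whether the two families coincide. Theorem A establishes this correspondence on the Weil–Petersson class, for all split groups, and determines the exact boundary regularity of that class. It does not use their theorems.

Asymptotic Plateau problems for maximal surfaces in pseudo-hyperbolic spaces are solved in [LTW24, LT23]; these concern groups of rank $2$. For simple groups of rank at least $3$, we know of no earlier general existence theorem for minimal discs with a prescribed, non-equivariant, positive boundary. A Liouville action for positive curves is introduced in [LTW26].

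Several ideas are borrowed.

- Solving nonlinear equations with Green's function as a barrier goes back to [DW91, Ni02].
- The domination inequality is due, for $\mathrm{SL}_n$, to Li [Li19] and Li–Mochizuki [LM23].
- Minimizing energy over conformal structures is Douglas' method, used for closed surfaces by Labourie [Lab08].
- Theorem C adapts the counterexamples to Labourie's conjecture in [Mar22, MSS22, SS22], and uses asymptotic decoupling as in [Moc16].

### 1.5. Proofs of main theorems and structure of paper

The characterizations we obtain are listed in Table 1.

| Characterization | Definition/Result | Brief description |
|---|---|---|
| 1 | Definition 1.1.1 | Logarithmic speeds in $H^{1/2}$ |
| 2 | Theorem 3.2.1 | Regular $L^2$ frame |
| 3 | Theorem A (2) | $L^2$ holomorphic differentials |
| 4 | Theorem A (3) | Finite renormalized energy |
| 5 | Theorem B | Finite renormalized area (for circles) |

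TABLE 1. Characterizations of Weil–Petersson positive curves.

Section 2 gathers background. Section 3 treats maps $\mathbf H\to G$ whose Maurer–Cartan form is $L^2$-close to the Fuchsian one; the difference plays the role of a Beltrami differential. Section 4 proves Parts (1) and (2) of Theorem A by two continuity arguments. The first uses total positivity, and the second the pointwise algebra of the Kostant slice. Section 5 proves Part (3). Section 6 proves Theorems B and C by minimizing $\mathcal E$ over the parametrizations of a circle.

## 2. Preliminaries

### 2.1. Function spaces

Norms, balls and the Laplacian on $\mathbf H$ are hyperbolic. Let $\mathcal L$ be the space of functions or tensors $h$ for which $z\mapsto\sup_{B(z,1)}|h|$ lies in $L^2$, with the corresponding norm. The choice of radius is immaterial. Elements of $\mathcal L$ are bounded and vanish at infinity.

A family is *dominated* if it is bounded by a single element of $\mathcal L$. *Dominated convergence* means locally uniform convergence of a dominated sequence. It implies uniform convergence and $L^2$ convergence. Every norm-convergent sequence in $\mathcal L$ has a dominated subsequence.

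If $d\ge0$ and $\Delta d\ge-h$ weakly, then
$$\sup_{B(z,1)}d\lesssim\int_{B(z,2)}d+\sup_{B(z,2)}|h|.\tag{2.1}$$
The Green operator $\mathcal G=(-\Delta)^{-1}$ is bounded on $L^2$, because the spectrum of $-\Delta$ starts at $1/4$. By (2.1) it is also bounded on $\mathcal L$.

For a tuple $q$ of holomorphic differentials, put $\hat q_j:=y^{m_j+1}q_j$. By the mean value property, $q\in\mathcal A^2$ if and only if $\hat q\in\mathcal L$, and the norms are comparable.

Finally, let $u_I$ be the mean of $u\in\dot H^{1/2}$ over an interval $I$. Trudinger's inequality and scale invariance give, for every $p$,
$$\frac1{|I|}\int_Ie^{p|u-u_I|}\le C(p,\|u\|).\tag{2.2}$$
In particular, each $\varphi_i$ is a quasisymmetric homeomorphism of $\mathbf R$.

### 2.2. Positivity

Let $N_{\ge0}$ be the monoid generated by the elements $\exp(tE_i)$, $t\geq0$. We use the following facts from [Lus94].

- The monoid $N_{\geq 0}$ is closed.
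- It is a disjoint union of cells $N(w)$ indexed by the Weyl group, and these multiply according to the Demazure product.
- The top cell $N_{>0}=N(w_0)$ is open in $N$. It consists of those $n\in N_{\ge0}$ for which $nB_-$ is transverse to $B_-$.

The *simple coordinates* are the homomorphisms $N\to\mathbf R$ dual to the $E_i$. A subset of $N_{\ge0}$ on which they are bounded is bounded. The simple coordinates of $n_u$ are the $\varphi_i$.

A quadruple of flags is *positive* if it is a $G$-translate of $(B_-,nB_-,nn'B_-,B_+)$ with $n,n'\in N_{>0}$. A curve is *positive* if it sends cyclically ordered quadruples to positive ones. By [FG06], the following lemma shows that $\xi_u$ is positive.

**Lemma 2.2.1.** *If $s<t$, then $n_u(s)^{-1}n_u(t)\in N_{>0}$.*

*Proof.* This element is a limit of products of generators, so it lies in $N_{\ge0}$. Its simple coordinates are positive, so its cell is indexed by an element involving every simple reflection. Subdivide $[s,t]$ into $\ell(w_0)$ intervals. The Demazure product of $\ell(w_0)$ such elements is $w_0$. $\square$

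**Lemma 2.2.2.** *Let $(P_1,P_2,P_3,P_4)$ be a limit of positive quadruples. If $P_2$ is transverse to $P_1$ and $P_3$, then it is transverse to $P_4$.*

*Proof.* Write the quadruples as $g_j(B_-,n_jB_-,n_jn_j'B_-,B_+)$, and put
$$D_j:=g_j\{mB_- : m\in N_{>0},\ m^{-1}n_jn_j'\in N_{>0}\}.$$
For fixed $j$, these $m$ form a bounded open subset of $N$. Hence $D_j$ is open, and each of its boundary points fails to be transverse to $g_jB_-$ or to $g_jn_jn'_jB_-$.

Let $O$ be a connected open neighbourhood of $P_2$ whose closure is transverse to $P_1$ and $P_3$. For large $j$, the set $O$ meets $D_j$ and avoids its boundary, so $O\subseteq D_j$. Thus $g_jB_+$ is transverse to every flag of $O$. Write $g_jB_+=h_jP_4$ with $h_j\to1$. Then $P_4$ is transverse to every flag of $h_j^{-1}O$, and this set contains $P_2$ for large $j$. $\square$

### 2.3. Harmonic maps

Let $\sigma$ be the Cartan involution, with $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $\rho\in\mathfrak a$ satisfy $\alpha_i(\rho)=1$ for all $i$. Normalize the $E_i$ so that, with $E:=\sum E_i$, the triple $(E,2\rho,-\sigma E)$ is a principal $\mathfrak{sl}_2$-triple. The Fuchsian plane lifts to $F_0(z):=\exp(xE)\,y^\rho$, whose Maurer–Cartan form is
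$$\omega_0=\frac{E\,dx+\rho\,dy}{y}.$$

Let $f$ and $f'=\exp_fY$ be maps into $\mathbf X$ with tension fields $\tau$ and $\tau'$, and put $d:=|Y|$. The second variation formula [SY79] gives, weakly,
$$\Delta d\ge-|\tau|-|\tau'|+c\,\mathbf 1_{\{0<d\le1\}}\,\frac{|[Y,df]|^2}{d},\tag{2.3}$$
where tangent spaces are identified with $\mathfrak p$. The last term is the curvature contribution. Indeed, on the eigenspace of $(\operatorname{ad}Y)^2$ with eigenvalue $\ell^2$, the Hessian of $d^2/2$ is at least $\ell\tanh(\ell/2)$.

### 2.4. The Hitchin section

A bar denotes conjugation of $\mathfrak g_{\mathbf C}$ with respect to $\mathfrak g$. Put
$$J:=\tfrac i2(E+\sigma E)\in i\mathfrak k,\qquad \Phi_0:=\tfrac14(E-\sigma E)-\tfrac i2\rho\in\mathfrak p_{\mathbf C},$$
so that $[J,\Phi_0]=-\Phi_0$. Let $V_1,\dots,V_r$ be a basis of the centralizer of $\overline\Phi_0$ with $[J,V_j]=m_jV_j$. The *Kostant slice* is $S(c):=\Phi_0+\sum c_jV_j$, for $c\in\mathbf C^r$.

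Let $\mathfrak b_J$ be the Borel subalgebra on which $\operatorname{ad}J\ge0$, and let $N_J$ be its unipotent group. We use the following results of Kostant and Kostant–Rallis [Kos63, Kos78, KR71].

- **(K1)** There are homogeneous generators $p_j$ of the invariant polynomials, of degree $m_j+1$, with $p_j(S(c))=c_j$.
- **(K2)** The element $S(c)$ lies in $\mathfrak p_{\mathbf C}$, and its centralizer in $\mathfrak k_{\mathbf C}$ is zero. The map $(g,c)\mapsto\operatorname{Ad}(g)S(c)$ is a local biholomorphism $K_{\mathbf C}\times\mathbf C^r\to\mathfrak p_{\mathbf C}$.
- **(K3)** The same formula defines an isomorphism of affine varieties $N_J\times\mathbf C^r\to\Phi_0+\mathfrak b_J$.
- **(K4)** Regular semisimple elements of $\mathfrak p_{\mathbf C}$ with the same invariants are $K_{\mathbf C}$-conjugate.

Given $F:\mathbf H\to G$, write $F^{-1}dF=\mathsf A+\theta+\bar\theta$, where $\mathsf A$ is $\mathfrak k$-valued and $\theta=\Phi\,dz/y$ is $\mathfrak p_{\mathbf C}$-valued. The map $f=F\cdot o$ has $e(f)=2|\Phi|^2$. It is harmonic if and only if $\bar\partial\theta+[\mathsf A^{0,1},\theta]=0$. Its differentials are then $q_j=p_j(\theta)$.

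Conversely, given holomorphic $q$ and a *gauge* $\gamma:\mathbf H\to K_{\mathbf C}$, define a $\mathfrak g$-valued form $\omega=\mathsf A+\theta+\bar\theta$ by
$$\mathsf A^{0,1}=-\bar\partial\gamma\,\gamma^{-1},\qquad\theta=\operatorname{Ad}(\gamma)S(q)\,dz .$$
The gauge solves *Hitchin's equation* if $\omega$ is flat. It then determines a harmonic map, up to the action of $G$. Multiplying $\gamma$ on the left by a $K$-valued function does not change this map. We may therefore write $\gamma=e^Wy^J$ with $W\in i\mathfrak k$, and then $\Phi=\operatorname{Ad}(e^W)S(\hat q)$. For $q=0$ and $W=0$, one finds $\omega=\omega_0$.

Let $\gamma_0$ be any gauge, with curvature $R_0$ and Higgs field $\Phi\,dz/y$, and let $e^W\gamma_0$ be a solution. Decompose $\Phi=\sum\Phi_\ell$ according to the eigenvalues $\ell$ of $\operatorname{ad}W$. Pairing the equation with $W$, and using Kato's inequality, gives the standard estimate (compare [Sim88, Section 3])
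$$\Delta|W|\ge-C|R_0|+\frac c{|W|}\sum_\ell\ell\,(e^{2\ell}-1)\,|\Phi_\ell|^2 .\tag{2.4}$$
Every term of the sum is non-negative.

For $\gamma_0=y^J$, the terms of $R_0$ that are linear in $\hat q$ vanish, because $[V_j,\overline\Phi_0]=0$. Hence
$$|R_0|\lesssim|\hat q|^2.\tag{2.5}$$

Let $\tilde\alpha_i$ and $\varpi_i$ be the simple roots and fundamental weights of $\mathfrak b_J$, for the Cartan subalgebra centralizing $J$. Write the Iwasawa decomposition in $G_{\mathbf C}$ as
$$\gamma\,y^{-J}=k\,e^v\,\nu,\tag{2.6}$$
with $k$ in the compact form, $v$ in the real span of the coroots, and $\nu\in N_J$.

**Definition 2.4.1.** A *Hitchin map* is the harmonic map of a solution $\gamma$ such that $\varpi_i(v)\le0$ for all $i$.

## 3. Square-integrable frames

Our first characterization involves no differential equation. A *frame* is a smooth map $F:\mathbf H\to G$, and its *defect* is $\mu:=F^{-1}dF-\omega_0$. We call $F$ an *$L^2$ frame* if $\mu\in\mathcal L$. A sequence of $L^2$ frames *converges* if the values at $i$ converge and the defects converge in the dominated sense.

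### 3.1. Boundary flags

Let $\mathcal U_\pm:=\{\exp(\zeta)B_\pm : \zeta\in\mathfrak n_\mp,\ |\zeta|\le1\}$. For a flag $P$, the *trajectory* $F(x+iy)^{-1}P$ along a vertical line is driven by $-\rho-\mu(y\partial_y)$. In the coordinate $\zeta$ it satisfies
$$y\partial_y|\zeta|\ge|\zeta|-C|\mu|\ \text{ in }\mathcal U_+,\qquad y\partial_y|\zeta|\le-|\zeta|+C|\mu|\ \text{ in }\mathcal U_- .\tag{3.1}$$
Fix a small $\eta>0$. Wherever $|\mu|\le\eta$, the flow maps $\mathcal U_+$ into itself and contracts it as $y$ decreases. It does the same to $\mathcal U_-$ as $y$ increases.

**Lemma 3.1.1.** *Let $F$ be an $L^2$ frame.*

1. *There is a unique flag $\xi(\infty)$ whose trajectory lies in $\mathcal U_+$ for all large $y$. It does not depend on $x$, and its trajectory tends to $B_+$ as $y\to\infty$.*
2. *For each $x$, there is a unique flag $\xi(x)$ whose trajectory lies in $\mathcal U_-$ for all small $y$. This trajectory tends to $B_-$ as $y\to0$, uniformly in $x$.*
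3. *For every $s$, $F(x+iy)^{-1}\xi(x+sy)\to\exp(sE)B_-$ as $y\to0$.*

*The flags $\xi(x)$ and $\xi(\infty)$ depend continuously on $F$.*

*Proof.* The compact sets $F(x+iy)\,\mathcal U_+$ are nested for large $y$, and by contraction they meet in a single point. The limit follows from (3.1). Independence of $x$ holds because $F(x+iy)^{-1}F(x'+iy)\to1$ as $y\to\infty$. The proof of (2) is the same. Part (3) follows from (2), since $F(x+iy)^{-1}F(x+sy+iy)\to\exp(sE)$.

Along a convergent sequence of frames, $|\mu|\le\eta$ outside a fixed compact set. Any limit of the boundary flags therefore has the property that characterizes the boundary flag of the limit. $\square$

We call $F$ *regular* if, for every $x$, the trajectory of $\xi(\infty)$ tends to $B_+$ as $y\to0$.

Suppose that this is so. Each vertical trajectory then enters the interior of $\mathcal U_+$ below the compact set where $|\mu|>\eta$, and it stays there. Only a compact interval of values of $x$ is involved, so
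$$F(z)^{-1}\xi(\infty)\in\mathcal U_+\quad\text{outside a compact set }Q.\tag{3.2}$$
Conversely, (3.2) implies regularity, by (3.1). The same argument shows that if $F_j\to F$ with $F$ regular, then (3.2) holds for all large $j$, with a fixed $Q$. In particular, regularity is an open condition.

### 3.2. The frame characterization

We say that $F$ is *asymptotic to $u$* if $b_u(z)^{-1}n_u(x)^{-1}F(z)\to1$ at infinity. An $L^2$ frame with this property is regular, and its boundary flags are given by $\xi_u$.

**Theorem 3.2.1.** *Every $u\in(\dot H^{1/2})^r$ has an $L^2$ frame asymptotic to it. Conversely, every regular $L^2$ frame has a left translate that is asymptotic to some $u$, and the class of $u$ in $(\dot H^{1/2}/\mathbf R)^r$ depends continuously on the frame.*

The two halves are proved in Sections 3.3 and 3.4.

### 3.3. An extension of Beurling–Ahlfors type

For $z=x+iy$, let $u^z(s)$ be $u(x+ys)$ minus the constant vector that makes $\int_0^1e^{u^z_i}=1$ for all $i$. Comparing differential equations gives
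$$n_u(x+ys)=n_u(x)\,b_u(z)\,n_{u^z}(s)\,b_u(z)^{-1}.\tag{3.3}$$

Fix a large $L$, and let $\operatorname{osc}_u(z)$ be the $L^2$ mean oscillation of $u$ over $[x-Ly,x+Ly]$. By Fubini's theorem, $\int\operatorname{osc}_u^2\,d\mathrm{Area}\lesssim\|u\|^2$. Enlarging $L$ controls local suprema, so $\|\operatorname{osc}_u\|_{\mathcal L}\lesssim\|u\|$. By (2.2) and the Cauchy–Schwarz inequality,
$$\|e^{u^z_i}-1\|_{L^1[-L,L]}\le C(\|u\|)\operatorname{osc}_u(z).\tag{3.4}$$
In particular, $n_{u^z}(s)\to\exp(sE)$ at infinity. With (3.3), this also shows that $\xi_u$ is continuous at $\infty$.

**Lemma 3.3.1.** *There is a frame $F_u$, asymptotic to $u$, whose defect and its first two derivatives are bounded by $C(\|u\|)\operatorname{osc}_u$. It depends continuously, in $C^\infty_{\rm loc}$, on $(e^{u_i})\in L^1_{\rm loc}$, and $F_0$ is the Fuchsian frame.*

*Proof.* Let $\chi$ be a smooth even probability density supported in $[-1,1]$. Define $m(z)\in N$ and $a(z)\in A$ by
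$$\int\log\big(m(z)^{-1}n_u(x+ys)\big)\chi(s)\,ds=0,\qquad \alpha_i(\log a(z))=\log\Big(y\int e^{u_i(x+ys)}\chi(s)\,ds\Big).$$
The first equation has a unique solution, found step by step along the lower central series of $N$. This solution is a polynomial in finitely many mollifications of polynomials in $n_u$. Hence $F_u:=ma$ is smooth, and depends continuously on $(e^{u_i})$. For $u=0$ it is the Fuchsian frame, because $\chi$ is even.

By (3.3) and uniqueness,
$$F_u(x+yw)=n_u(x)\,b_u(z)\,F_{u^z}(w),\qquad w\in\mathbf H.$$
The functions $e^{\pm u^z_i}$ are bounded in $L^1[-L,L]$, by (2.2). On such a set, Grönwall's inequality shows that the $3$-jet of $F_{u^z}$ at $i$ is a Lipschitz function of $(e^{u^z_i})\in L^1[-L,L]$. The lemma now follows from (3.4). $\square$

### 3.4. Regular frames have Weil–Petersson boundary

*Proof of the converse in Theorem 3.2.1.* Translate $F$ so that $\xi(\infty)=B_+$.

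*Step 1: the parallel flag is $L^2$-close to $B_+$.* Let $\delta(z)$ be the value of $|\zeta|$ at $F(z)^{-1}B_+$ when this flag lies in $\mathcal U_+$, and let $\delta(z)=1$ otherwise. By (3.1) and (3.2),
$$y\partial_y\delta\ge\delta-Ch,\qquad h:=|\mu|+\mathbf 1_Q .$$
Since $\delta$ is bounded,
$$\delta(x+iy)\le C\int_y^\infty\frac yt\,h(x+it)\,\frac{dt}t.\tag{3.5}$$
So $\delta$ vanishes at infinity. In the variable $\log y$, (3.5) bounds $y^{-1/2}\delta$ by the convolution of $y^{-1/2}h$ with an integrable kernel. Hence $\delta\in L^2(y^{-2}dx\,dy)$.

*Step 2: the Iwasawa gauge.* Write $F=nak$. Since $k^{-1}B_+=F^{-1}B_+$, outside a large ball $k$ lies within $O(\delta)$ of a fixed element of the finite group $M$. After translating $F$ by the inverse of this element, $|k-1|\lesssim\delta$ outside that ball.

The form $\omega':=(na)^{-1}d(na)$ takes values in $\mathfrak a\oplus\mathfrak n$. It is therefore determined by its $\mathfrak p$-part, which is $\operatorname{Ad}(k)$ applied to the $\mathfrak p$-part of $\omega_0+\mu$. Thus $\mu':=\omega'-\omega_0$ satisfies $|\mu'|\lesssim\delta+h$. It lies in $L^2$ and vanishes at infinity.

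*Step 3: the boundary values.* Put $U_i:=\alpha_i(\log a)-\log y$. Then $|dU|\lesssim|\mu'|$, so $U$ has finite Dirichlet energy. It has a trace $u\in(\dot H^{1/2})^r$, and the functions $U(\cdot+iy)$ are bounded in $\dot H^{1/2}$ and converge to $u$ in $L^2_{\rm loc}$. By (2.2), their exponentials converge in $L^p_{\rm loc}$ for every finite $p$.

On the root space of $\sum k_i\alpha_i$, the operator $\operatorname{Ad}(a)$ is multiplication by $\prod(ye^{U_i})^{k_i}$. Therefore
$$n^{-1}\partial_xn=y^{-1}\operatorname{Ad}(a)\big(E+\mu'_{\mathfrak n}(y\partial_x)\big)\longrightarrow\sum e^{u_i}E_i\quad\text{in }L^1_{\rm loc},\text{ as }y\to0.\tag{3.6}$$

Since $\mu'$ is bounded and vanishes at infinity, $|U_i(x+iy)-U_i(x+it)|\le\frac12\log(y/t)+C$ for $t<y$. Integrating $n^{-1}\partial_yn=\operatorname{Ad}(a)\mu'_{\mathfrak n}(\partial_y)$ shows that $n(x):=\lim_{y\to0}n(x+iy)$ exists, and that
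$$\big|\log\big(a(z)^{-1}n(x)^{-1}n(z)a(z)\big)\big|\lesssim\int_0^y\Big(\frac ty\Big)^{1/2}|\mu'|(x+it)\,\frac{dt}t.\tag{3.7}$$
The right-hand side vanishes at infinity. By (3.6), after a left translation by $n(0)^{-1}$, we have $n(x)=n_u(x)$.

*Step 4: asymptotics.* As $z$ tends to infinity, the $i$-th simple coordinate of $n$ increases by $ye^{U_i(z)}(1+o(1))$ between $z$ and $z+y$. By (3.7), its values at these points differ from $\varphi_i(x)$ and $\varphi_i(x+y)$ by $o(ye^{U_i(z)})$. Hence $a^{-1}b_u\to1$. Together with (3.7) and $k\to1$, this shows that $F$ is asymptotic to $u$.

*Step 5: continuity.* Let $F_j\to F$. The set $Q$ can be fixed, and the normalizing translations in Steps 1 and 2 can be chosen to converge. By (3.5), the forms $dU_j$ are bounded by a single $L^2$ function, and they converge pointwise to $dU$. They therefore converge in $L^2$, and the traces converge in $(\dot H^{1/2}/\mathbf R)^r$. $\square$

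### 3.5. Regularity is closed

Positivity enters through the following lemma.

**Lemma 3.5.1.** *Let $F$ be an $L^2$ frame, let $x\in\mathbf R$, and let $P$ be a flag. Let $y\to0$, or else let $y\to\infty$ with $F$ regular. Suppose that $(\xi(x-y),\xi(x),\xi(x+y),P)$ is a limit of positive quadruples for all but finitely many $y$. Then $F(x+iy)^{-1}P\to B_+$.*

*Proof.* The images of the first three flags under $F(x+iy)^{-1}$ converge to $\exp(-E)B_-$, $B_-$ and $\exp(E)B_-$. For $y\to0$ this is Lemma 3.1.1. For $y\to\infty$ it follows from Theorem 3.2.1, (3.3) and (3.4). These three limits are pairwise transverse.

By Lemma 2.2.2, every accumulation point of $F(x+iy)^{-1}P$ is transverse to $B_-$. Since $\mu$ vanishes at infinity, the compact set of accumulation points is invariant under the whole one-parameter group generated by $\rho$. The only non-empty compact invariant subset of $N_-B_+$ is $\{B_+\}$. $\square$

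**Corollary 3.5.2.** *In a continuous path of $L^2$ frames, if one frame is regular, then all are.*

*Proof.* Openness was shown in Section 3.1. Let $F_j\to F$ with $F_j$ regular. The boundary curves of the $F_j$ are positive, by Theorem 3.2.1 and Lemma 2.2.1, and they converge pointwise to that of $F$. Apply Lemma 3.5.1 with $P=\xi(\infty)$ and $y\to0$. $\square$

## 4. Harmonic extensions

This section proves Parts (1) and (2) of Theorem A. We use the standard interior estimates for harmonic maps and for Hitchin's equation. A solution at bounded distance from a reference of bounded geometry has uniformly bounded derivatives. Linear Schauder theory then bounds the derivatives of the difference on $B(z,1)$ by the suprema, over $B(z,2)$, of the difference and of the error of the reference.

### 4.1. From differentials to curves

**Lemma 4.1.1.** *For every $q\in\mathcal A^2$, Hitchin's equation has a unique solution $\gamma_q=e^Wy^J$ with $W\to0$ at infinity. The norms of $W$ and $\nabla W$ in $\mathcal L$ are bounded in terms of $\|q\|$. The associated frame $F^q$, normalized by $F^q(i)=1$, is a regular $L^2$ frame. If $\hat q^j\to\hat q$ in the dominated sense, then $F^{q^j}\to F^q$.*

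*Proof.* On each ball, solve the equation with $W=0$ on the boundary. This is possible by Donaldson's theorem [Don92], whose heat flow preserves the structure group. By (2.4) and (2.5),
$$|W|\le C\,\mathcal G|\hat q|^2.\tag{4.1}$$
Letting the radius tend to infinity gives a solution on $\mathbf H$ satisfying (4.1). Thus $W\in\mathcal L$, and $\nabla W\in\mathcal L$ by the interior estimates. The defect of $F^q$ is $O(|\hat q|+|W|+|\nabla W|)$, so $F^q$ is an $L^2$ frame.

By (2.4), the distance between two solutions is subharmonic, and uniqueness follows from the maximum principle. For a dominated sequence, (4.1) gives domination of the defects, and compactness and uniqueness give their local convergence.

In particular, $t\mapsto F^{tq}$ is a continuous path starting at the Fuchsian frame. By Corollary 3.5.2, $F^q$ is regular. $\square$

By Theorem 3.2.1, we obtain a map
$$\Psi:\mathcal A^2\to(\dot H^{1/2}/\mathbf R)^r$$
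such that a translate of $F^q$ is asymptotic to $\Psi(q)$. It is continuous, since norm-convergent sequences have dominated subsequences.

### 4.2. From curves to harmonic maps

**Lemma 4.2.1.** *For every $u$, there is a unique harmonic map $f_u$ with $d(f_u,\beta_u)\to0$ at infinity. It lifts to an $L^2$ frame $\tilde F_u$ asymptotic to $u$. The path $t\mapsto\tilde F_{tu}$ is continuous. The differentials $\Theta(u)$ of $f_u$ lie in $\mathcal A^2$ and depend continuously on $u$.*

*Proof.* By Lemma 3.3.1, the tension field of $F_u\cdot o$ is $O(\operatorname{osc}_u)$. Solve the Dirichlet problem on balls, with boundary values $F_u\cdot o$ [Ham75]. By (2.3), the solutions lie within distance $C\,\mathcal G\operatorname{osc}_u$ of $F_u\cdot o$. In the limit we obtain a harmonic map
$$f_u=F_ue^Y\cdot o,\qquad Y:\mathbf H\to\mathfrak p,\qquad |Y|\le C\,\mathcal G\operatorname{osc}_u .$$
Then $Y$ and $\nabla Y$ lie in $\mathcal L$, so $\tilde F_u:=F_ue^Y$ is an $L^2$ frame asymptotic to $u$. Uniqueness follows from (2.3) and the maximum principle.

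The Higgs field of $\tilde F_u$ satisfies $\Phi-\Phi_0\in\mathcal L$. Since $p_j(\Phi_0)=0$, the functions $\hat q_j=p_j(\Phi)$ lie in $\mathcal L$.

The functions $\operatorname{osc}_{tu}$, $0\le t\le1$, are dominated. If $u^j\to u$ in norm, then so are the functions $\operatorname{osc}_{u^j}$ along a subsequence. In both cases, compactness and uniqueness give dominated convergence of the defects, and hence of the $\hat q_j$. $\square$

### 4.3. The extension lies in the Hitchin section

**Lemma 4.3.1.** *Up to left translation, $\tilde F_u$ is the product of $F^{\Theta(u)}$ with a $K$-valued function tending to $1$ at infinity.*

*Proof.* Let $\mathsf A^t$, $\Phi^t$ and $q^t$ be the data of $\tilde F_{tu}$, for $0\le t\le1$. The map $t\mapsto\Phi^t$ is continuous in the uniform norm, and $\Phi^t\to\Phi_0$ at infinity.

Let $T$ be the set of $t$ for which there is a continuous $g^t:\mathbf H\to K_{\mathbf C}$, tending to $1$ at infinity, with
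$$\Phi^t=\operatorname{Ad}(g^t)S(\hat q^t).$$
Clearly $0\in T$.

Let $t\in T$. By (K2), $g^t$ is smooth. With $\gamma:=g^ty^J$ we have $\theta^t=\operatorname{Ad}(\gamma)S(q^t)\,dz$. Since $q^t$ is holomorphic, harmonicity reads
$$\big[(\mathsf A^t)^{0,1}+\bar\partial\gamma\,\gamma^{-1},\ \theta^t\big]=0.$$
The first entry lies in $\mathfrak k_{\mathbf C}$, so it vanishes by (K2). Hence $\gamma$ solves Hitchin's equation. By Lemma 4.1.1, it equals $\gamma_{q^t}$ up to a $K$-valued function tending to $1$. It therefore suffices to prove that $1\in T$.

The differentials $q^t$ are bounded in $\mathcal A^2$. By (4.1), the pairs $(g^t(z),\hat q^t(z))$ lie in a compact subset of $K_{\mathbf C}\times\mathbf C^r$ that is independent of $t\in T$ and of $z$. On this set, the local inverses provided by (K2) are defined on balls of a uniform radius.

There is thus $\epsilon>0$ with the following property. If $t\in T$ and $|t'-t|<\epsilon$, then $\Phi^{t'}(z)=\operatorname{Ad}(g')S(c')$ for a unique $(g',c')$ near $(g^t(z),\hat q^t(z))$. This pair is continuous in $z$. By (K1), $c'=\hat q^{t'}(z)$. Moreover $g'\to1$ at infinity, because $\Phi^{t'}\to\Phi_0$. Hence $t'\in T$, and so $T=[0,1]$. $\square$

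*Proof of Parts (1) and (2) of Theorem A.* Part (1) is contained in Lemma 4.2.1.

If $u=\Psi(q)$, then a translate of $F^q\cdot o$ is harmonic and asymptotic to $\beta_u$. It therefore equals $f_u$, and $\Theta(\Psi(q))=q$. Conversely, by Lemma 4.3.1, a translate of $F^{\Theta(u)}$ is asymptotic to $u$, so $\Psi(\Theta(u))=u$. Both $\Psi$ and $\Theta$ are continuous. $\square$

## 5. Renormalized energy

Part (3) of Theorem A follows from the next result, which also provides the coercivity needed in Section 6.

**Theorem 5.1.** *For $q\in\mathcal A^2$, the map $F^q\cdot o$ is a Hitchin map of finite renormalized energy. Conversely, let $f$ be a Hitchin map with differentials $q$. Then $e(f)\ge e_0$. If $\mathcal E(f)\le\Lambda$, then $q\in\mathcal A^2$ with $\|q\|\le C(\Lambda)$, and $f$ is a translate of $F^q\cdot o$.*

Write $\Phi_0=\sum\Phi_{0,i}$, with $\Phi_{0,i}$ in the root space of $-\tilde\alpha_i$. In the notation of (2.6),
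$$\operatorname{Ad}(k^{-1})\Phi=\sum_ie^{-\tilde\alpha_i(v)}\Phi_{0,i}+\Xi,\qquad\Xi\in\mathfrak b_J.\tag{5.1}$$

### 5.1. Domination and finiteness

**Lemma 5.1.1.** *The solution $\gamma_q$ satisfies $\varpi_i(v)\le0$ for all $i$.*

*Proof.* Let $s_0$ be a highest weight vector in a representation of $G_{\mathbf C}$ whose highest weight is a positive multiple of $\varpi_i$. The section $s:=\gamma s_0$ is holomorphic. The curvature formula for its norm, combined with Hitchin's equation, gives
$$\Delta\log|s|\ge-c\,\frac{|\Phi s|^2-|\Phi^*s|^2}{|s|^2},$$
with equality in the Fuchsian case.

In (5.1), the term $\Xi$ contributes at least as much to $|\Phi^*s|^2$ as to $|\Phi s|^2$. Among the other terms, only $\Phi_{0,i}$ acts non-trivially on $s_0$. Comparing with the Fuchsian case, we obtain
$$\Delta\varpi_i(v)\ge\varpi_i(J)\big(1-e^{-2\tilde\alpha_i(v)}\big).$$

Now $v\to0$ at infinity. Suppose that $t:=\max_{i,z}\varpi_i(v(z))/\varpi_i(J)$ is positive, and is attained at $(i,z)$. There $\varpi_j(v-tJ)\le0$ for all $j$, with equality for $j=i$. The off-diagonal entries of the Cartan matrix are non-positive, so $\tilde\alpha_i(v)\ge t\,\tilde\alpha_i(J)>0$. Thus $\Delta\varpi_i(v)>0$ at a maximum of $\varpi_i(v)$, which is impossible. $\square$

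**Lemma 5.1.2.** *For $q\in\mathcal A^2$, we have $\mathcal E(F^q\cdot o)<\infty$.*

*Proof.* Both $W$ and $\hat q$ are bounded. By (K2) and compactness, $|[W,S(\hat q)]|\gtrsim|W|$. So (2.4) and (2.5) give
$$\Delta|W|\ge c|W|-C|\hat q|^2.$$
By the maximum principle, $|W|\le C(c-\Delta)^{-1}|\hat q|^2$. This resolvent is bounded on $L^1$, so $W\in L^1$. Since $\Phi_0$ is orthogonal to every $V_j$,
$$e-e_0=2|\operatorname{Ad}(e^W)S(\hat q)|^2-2|\Phi_0|^2=O(|W|+|\hat q|^2),$$
which is integrable. $\square$

### 5.2. Coercivity

*Proof of Theorem 5.1.* It remains to prove the converse statements. Put $\varepsilon:=e(f)-e_0$. By (5.1),
$$\tfrac12\varepsilon\ge|\Xi|^2-2\sum_i\tilde\alpha_i(v)\,|\Phi_{0,i}|^2.$$
Since $[\Phi_0,\Phi_0^*]$ is a negative multiple of $J$, the sum is a positive multiple of $\langle v,J\rangle$. By Definition 2.4.1, $v$ is a non-positive combination of simple coroots, so $\langle v,J\rangle\le-c|v|$. Therefore
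$$|v|+|\Xi|^2\lesssim\varepsilon,\tag{5.2}$$
and in particular $\varepsilon\ge0$.

Next, $\operatorname{Ad}(\nu)S(\hat q)=\Phi_0+\operatorname{Ad}(e^{-v})\Xi$. By (K3), $\log\nu$ and $\hat q$ are polynomials in $\operatorname{Ad}(e^{-v})\Xi$ without constant term. With (5.2), this gives
$$|\hat q|\lesssim\varepsilon^{1/2}\ \text{ where }\varepsilon\le1,\qquad |W|\lesssim\varepsilon^{1/2}+\varepsilon\ \text{ everywhere}.\tag{5.3}$$

Suppose that $\mathcal E(f)\le\Lambda$. The function $|q_j|^{2/(m_j+1)}$ is subharmonic, and $|\hat q_j|^{2/(m_j+1)}\lesssim e(f)$. Averaging over unit balls gives $|\hat q|\le C(\Lambda)$. With (5.3), we get $|\hat q|^2\le C(\Lambda)\,\varepsilon$ everywhere, so $\|q\|\le C(\Lambda)$.

Finally, $\Delta|W|\ge-C|\hat q|^2$, and $\int_{B(z,2)}|W|\to0$ at infinity by (5.3). By (2.1), $W\to0$ at infinity. Lemma 4.1.1 then shows that the solution is $\gamma_q$. $\square$

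## 6. Minimal discs

We now fix a Weil–Petersson circle and minimize $\mathcal E$ over its parametrizations.

Normalize all tuples by $\varphi_i(1)=1$, and write $f_\varphi$ and $\beta_\varphi$ for $f_u$ and $\beta_u$. Fix a Weil–Petersson tuple $\varphi^0$. Let $\mathcal P$ be the set of Weil–Petersson tuples of the form $\varphi^0\circ\psi$, where $\psi$ is an increasing homeomorphism of $\mathbf R$ fixing $0$ and $1$. All of these parametrize the same circle.

**Theorem 6.1.** *The function $\varphi\mapsto\mathcal E(f_\varphi)$ attains its minimum on $\mathcal P$. Every minimizer is conformal, and minimizes area among the immersions that agree with it outside a compact set.*

### 6.1. Weak compactness

A minimizing sequence may concentrate at points of the boundary. Positivity prevents this from changing the limit curve.

**Lemma 6.1.1.** *Let $q^j$ be bounded in $\mathcal A^2$ and converge locally uniformly to $q$. Then the defects of $F^{q^j}$ converge locally uniformly to that of $F^q$, and the normalized tuples $\varphi^j$ converge locally uniformly to the tuple $\varphi$ of $q$.*

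*Proof.* It suffices to argue along subsequences. The fields $W_j$ are bounded in $\mathcal L$. Any local limit of them lies in $\mathcal L$, and so is the solution of Lemma 4.1.1 for $q$. This proves the first assertion. Let $\xi_j$ and $\xi$ be the boundary curves of the frames.

The defects $\mu_j$ are bounded in $\mathcal L$, so the set $\{|\mu_j|>\eta\}$ is covered by a bounded number of unit balls. Along a subsequence, each of these balls either stays in a compact set or converges to a point of $\mathbf{RP}^1$.

There are thus $y_0>0$ and a finite set $Z\subset\mathbf R$ such that, for $x\notin Z$ and $j$ large, $|\mu_j|\le\eta$ on $\{x+iy : y\le y_0\}$. On this ray, the trajectory of $\xi_j(x)$ stays in $\mathcal U_-$. By Lemma 3.1.1,
$$\xi_j(x)\to\xi(x)\quad\text{for all }x\in\mathbf R\setminus Z.$$

Let $P$ be a limit of $\xi_j(\infty)$, and fix $x_0\notin Z$. For all but finitely many $y$, the quadruple $(\xi(x_0-y),\xi(x_0),\xi(x_0+y),P)$ is a limit of positive quadruples. Lemma 3.5.1, with $y\to\infty$, gives $P=\xi(\infty)$.

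We may therefore choose a convergent sequence in $G$ that sends $(\xi_j(x_0),\xi_j(\infty))$ to $(B_-,B_+)$. Taking simple coordinates, we find non-zero constants $c_{ij}$ and $c_i$ such that
$$c_{ij}\big(\varphi_i^j(x)-\varphi^j_i(x_0)\big)\longrightarrow c_i\big(\varphi_i(x)-\varphi_i(x_0)\big),\qquad x\notin Z.$$
These functions are monotone and the limit is continuous, so the convergence is locally uniform on $\mathbf R$. Evaluating at $0$ and $1$ fixes the constants, and gives $\varphi^j\to\varphi$. $\square$

### 6.2. Comparison

For a conformal structure $\mathsf c$ on $\mathbf H$, let $\mathsf e_{\mathsf c}(f)$ be the energy $2$-form of $f$. We omit the subscript for the standard structure.

**Lemma 6.2.1.** *Let $\varphi\in\mathcal P$ and $f=f_\varphi$. Let $\tilde f$ be a smooth map and $\mathsf c$ a smooth conformal structure which agree, outside a compact set, with $f$ and with the standard structure. Then there is $\varphi'\in\mathcal P$ such that*
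$$\mathcal E(f_{\varphi'})\le\mathcal E(f)+\int_{\mathbf H}\big(\mathsf e_{\mathsf c}(\tilde f)-\mathsf e(f)\big).$$

*Proof.* Let $w:(\mathbf H,\mathsf c)\to\mathbf H$ be the uniformizing map fixing $0$, $1$ and $\infty$. By reflection, it is holomorphic near $\mathbf{RP}^1$. Thus $\psi:=w^{-1}|_{\mathbf R}$ is bi-Lipschitz, and $\log\psi'$ is smooth on $\mathbf{RP}^1$. Hence $\varphi':=\varphi\circ\psi$ lies in $\mathcal P$. By definition of $\beta$,
$$\beta_{\varphi'}(x+iy)=\beta_\varphi\big(\psi(x)+i(\psi(x+y)-\psi(x))\big).$$
The distance from the argument on the right to $w^{-1}(x+iy)$ vanishes at infinity, and $f$ is Lipschitz. So the $\mathsf c$-harmonic map $g:=f_{\varphi'}\circ w$ satisfies $d:=d(g,\tilde f)\to0$ at infinity.

Outside a compact set, $g$ and $\tilde f=f$ are both harmonic for the standard structure, and $df$ is close to its Fuchsian value. The principal $\mathfrak{sl}_2$ has trivial centralizer in $\mathfrak g$, so (2.3) gives $\Delta d\ge cd$ there. Let $\varrho$ be the distance to $i$. For small $\kappa>0$, the function $e^{-(1+\kappa)\varrho}$ is a supersolution, and so
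$$d\lesssim e^{-(1+\kappa)\varrho}.\tag{6.1}$$

Write $\tilde f=\exp_gY$. Energy density is convex along geodesic homotopies, and $g$ is harmonic. Hence $\mathsf e_{\mathsf c}(\tilde f)-\mathsf e_{\mathsf c}(g)$ is at least the divergence of $\langle Y,dg\rangle$. The circle of radius $R$ has length $O(e^R)$, so (6.1) gives
$$\int_{B(i,R)}\mathsf e_{\mathsf c}(g)\le\int_{B(i,R)}\mathsf e_{\mathsf c}(\tilde f)+o(1).\tag{6.2}$$

It remains to compare the subtracted terms. Near infinity, the pull-back by $w$ of the hyperbolic metric is $e^{2s}$ times the hyperbolic metric. In the disc model, $s$ is analytic across the circle, vanishes on it, and is even under reflection. So $s$ and its gradient are $O(e^{-2\varrho})$. By the Gauss–Bonnet theorem, the areas of $w(B(i,R))$ and $B(i,R)$ differ by the flux of $\nabla s$ through $\partial B(i,R)$, which tends to $0$.

Subtract $e_0$ times these areas from the two sides of (6.2), and let $R\to\infty$. $\square$

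### 6.3. Existence

*Proof of Theorem 6.1.* Let $\varphi^j=\varphi^0\circ\psi_j$ be a minimizing sequence. By Theorem 5.1, its differentials are bounded in $\mathcal A^2$. Along a subsequence, they converge locally uniformly to some $q\in\mathcal A^2$, with tuple $\varphi$.

By Lemma 6.1.1, $\psi_j=(\varphi_1^0)^{-1}\circ\varphi_1^j$ converges to the homeomorphism $\psi:=(\varphi^0_1)^{-1}\circ\varphi_1$, and $\varphi=\varphi^0\circ\psi$. So $\varphi\in\mathcal P$. The non-negative densities $e-e_0$ converge pointwise, and by Fatou's lemma $\varphi$ is a minimizer.

Let $f$ be any minimizer. By Lemma 6.2.1,
$$\int\big(\mathsf e_{\mathsf c}(\tilde f)-\mathsf e(f)\big)\ge0\tag{6.3}$$
for all admissible $\tilde f$ and $\mathsf c$.

First take $\tilde f=f$, and let $\mathsf c$ have Beltrami coefficient $t\mathsf b$, with $\mathsf b$ smooth and compactly supported. The derivative of the left-hand side at $t=0$ is a non-zero multiple of the real part of the pairing of $\mathsf b$ with the Hopf differential of $f$. The Hopf differential therefore vanishes, and $f$ is conformal.

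Now let $\tilde f$ be an immersion, and let $\mathsf c$ be its induced conformal structure. Both energy forms in (6.3) are then area forms, so $f$ minimizes area. $\square$

*Proof of Theorem B.* By Theorem 6.1 and Theorem A, every Weil–Petersson circle bounds an area-minimizing Hitchin minimal disc with $\mathcal E<\infty$. Conversely, by Theorem A, a Hitchin minimal disc with $\mathcal E<\infty$ is some $gf_u$, and its boundary $g\xi_u$ is Weil–Petersson.

For such a disc, $\nabla df=O(|\hat q|+|\nabla\hat q|+|W|+|\nabla W|)$, since the Fuchsian plane is totally geodesic. So $\nabla df\in L^2$. The second fundamental form is the normal part of $\nabla df$, and the induced metric is bi-Lipschitz to the hyperbolic one. Hence $\int\|\mathrm{I\!I}\|^2\,d\mathrm{Area}<\infty$. $\square$

### 6.4. Non-uniqueness

*Proof of Theorem C.* By Theorem 6.1, it suffices to find a Hitchin minimal disc of finite renormalized area that does not minimize area. Its renormalized area then exceeds that of the minimizer with the same boundary circle.

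*Step 1: an unstable surface in a flat.* Choose orthonormal vectors $\epsilon_1,\epsilon_2,\epsilon_3\in\mathfrak a$ whose span lies in no root hyperplane. Identify $\mathbf H$ conformally with the disc $\{|\zeta|<2\}$, and put
$$\lambda:=(1-\zeta^2)\,\epsilon_1+i(1+\zeta^2)\,\epsilon_2+2\zeta\,\epsilon_3,\qquad\mathsf x:=2\operatorname{Re}\int\lambda\,d\zeta .$$
The map $\mathsf x$ is a piece of Enneper's surface in $\mathfrak a$. It is unstable, because its Gauss image contains a closed hemisphere in its interior.

The element $\lambda(\zeta)$ is regular outside a finite set $Z$. Points have zero capacity, so there is a smooth $\mathfrak a$-valued variation $\mathsf v$, compactly supported outside $Z$, such that $\mathsf x+s\mathsf v$ is an immersion of smaller area than $\mathsf x$ for all small $s>0$.

For $R\geq1$, let $q^R$ have components $p_j(R\lambda\,d\zeta)$. These are polynomial, so $q^R\in\mathcal A^2$. Since $\lambda$ is isotropic for the Killing form, $f^R:=F^{q^R}\cdot o$ is a Hitchin minimal disc of finite renormalized area.

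*Step 2: decoupling.* By (K2) and (K4), near each point outside $Z$ there is a holomorphic gauge $\gamma_\infty$ with Higgs field $R\lambda\,d\zeta$. It is unique up to $M$. It solves Hitchin's equation, with $\mathsf A=0$ and $\omega=R\,d\mathsf x$. Up to $K$, write $\gamma_{q^R}=e^W\gamma_\infty$.

Let $\ell$ now range over the eigenvalues of $\operatorname{ad}(W/|W|)$. Since $[\lambda,\bar\lambda]=0$, we have $\sum\ell|\lambda_\ell|^2=0$. Since $\lambda$ is regular, $\sum\ell^2|\lambda_\ell|^2\ge c$, locally uniformly outside $Z$. So some $\ell\ge c'$ has $|\lambda_\ell|^2\ge c'$. By (2.4),
$$\Delta|W|\ge cR^2\big(e^{c|W|}-1\big).$$
The Keller–Osserman bound shows that $W$ is locally bounded, uniformly in $R$. The inequality $\Delta|W|\ge c^2R^2|W|$ then gives $W=O(e^{-c''R})$ locally. Interior estimates on balls of radius $1/R$ give the same decay, with a smaller rate, for $\nabla W$.

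Thus, on the support of $\mathsf v$, the map $f^R$ has local frames $F$, defined up to right multiplication by $M$, with
$$F^{-1}dF=R\,d\mathsf x+O(e^{-c_1R}).$$

*Step 3: the competitor.* Since $M$ centralizes $\mathfrak a$, the map $\tilde f:=F\exp(sR\mathsf v)\cdot o$ is well defined. It equals $f^R$ outside the support of $\mathsf v$. Its frame has Maurer–Cartan form
$$R\,d(\mathsf x+s\mathsf v)+O\big(e^{-c_1R+CsR}\big).$$
Fix $s>0$ small enough that $Cs<c_1/2$, and let $R\to\infty$. Then $\tilde f$ is an immersion for large $R$. The difference between the areas of $\tilde f$ and $f^R$, divided by $R^2$, converges to the difference between the areas of $\mathsf x+s\mathsf v$ and $\mathsf x$, which is negative. So $f^R$ does not minimize area for large $R$. $\square$

## References

- [Bis25] C. Bishop, *Weil–Petersson curves, β-numbers, and minimal surfaces*, Ann. of Math. 202 (2025).
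- [BS10] F. Bonsante, J.-M. Schlenker, *Maximal surfaces and the universal Teichmüller space*, Invent. Math. 182 (2010).
- [Cui00] G. Cui, *Integrably asymptotic affine homeomorphisms of the circle and Teichmüller spaces*, Sci. China Ser. A 43 (2000).
- [DMM26] F. Diaf, V. Marković, A. Mesbah, *Harmonic extension of Weil–Petersson circle homeomorphisms*, arXiv:2606.11141.
- [DMSST26] F. Diaf, A. Moriani, R. Smaï, G. Smith, E. Trebeschi, *Weil–Petersson homeomorphisms, minimal lagrangian diffeomorphisms, and maximal surfaces in anti-de Sitter space*, arXiv:2604.17804.
- [Don92] S. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992).
- [DW91] W. Ding, Y. Wang, *Harmonic maps of complete noncompact Riemannian manifolds*, Internat. J. Math. 2 (1991).
- [FG06] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).
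- [Ham75] R. Hamilton, *Harmonic maps of manifolds with boundary*, Lecture Notes in Math. 471 (1975).
- [Hit92] N. Hitchin, *Lie groups and Teichmüller space*, Topology 31 (1992).
- [Kos63] B. Kostant, *Lie group representations on polynomial rings*, Amer. J. Math. 85 (1963).
- [Kos78] B. Kostant, *On Whittaker vectors and representation theory*, Invent. Math. 48 (1978).
- [KR71] B. Kostant, S. Rallis, *Orbits and representations associated with symmetric spaces*, Amer. J. Math. 93 (1971).
- [Lab08] F. Labourie, *Cross ratios, Anosov representations and the energy functional on Teichmüller space*, Ann. Sci. ÉNS 41 (2008).
- [Li19] Q. Li, *Harmonic maps for Hitchin representations*, Geom. Funct. Anal. 29 (2019).
- [LM23] Q. Li, T. Mochizuki, *Higgs bundles in the Hitchin section over non-compact hyperbolic surfaces*, arXiv:2307.03365.
- [LT23] F. Labourie, J. Toulisse, *Quasicircles and quasiperiodic surfaces in pseudo-hyperbolic spaces*, Invent. Math. 233 (2023).
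- [LTW24] F. Labourie, J. Toulisse, M. Wolf, *Plateau problems for maximal surfaces in pseudo-hyperbolic spaces*, Ann. Sci. ÉNS 57 (2024).
- [LTW26] F. Labourie, J. Toulisse, Y. Wang, *Lorentz–Epstein surfaces and a Liouville action for positive curves*, arXiv:2603.09598.
- [Lus94] G. Lusztig, *Total positivity in reductive groups*, Progr. Math. 123 (1994).
- [Mar17] V. Marković, *Harmonic maps and the Schoen conjecture*, J. Amer. Math. Soc. 30 (2017).
- [Mar22] V. Marković, *Non-uniqueness of minimal surfaces in a product of closed Riemann surfaces*, Geom. Funct. Anal. 32 (2022).
- [Moc16] T. Mochizuki, *Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces*, J. Topol. 9 (2016).
- [MSS22] V. Marković, N. Sagman, P. Smillie, *Unstable minimal surfaces in $\mathbf R^n$ and in products of hyperbolic surfaces*, arXiv preprint (2022).
- [MY26] G. Martin, C. Yao, *Integrable distortion I: Weil–Petersson circle homeomorphisms and the Schoen conjecture*, arXiv:2610.25580.
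- [Ni02] L. Ni, *The Poisson equation and Hermitian–Einstein metrics on holomorphic vector bundles over complete noncompact Kähler manifolds*, Indiana Univ. Math. J. 51 (2002).
- [RS25] J. M. Riestenberg, P. Smillie, *Harmonic maps to Hadamard spaces and a universal higher Teichmüller space*, arXiv:2511.11469.
- [She18] Y. Shen, *Weil–Petersson Teichmüller space*, Amer. J. Math. 140 (2018).
- [Sim88] C. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).
- [SS22] N. Sagman, P. Smillie, *Unstable minimal surfaces in symmetric spaces of non-compact type*, arXiv preprint (2022).
- [ST20] Y. Shen, S. Tang, *Weil–Petersson Teichmüller space II*, Adv. Math. 359 (2020).
- [SY79] R. Schoen, S.-T. Yau, *Compact group actions and the topology of manifolds with non-positive curvature*, Topology 18 (1979).
- [TT06] L. Takhtajan, L.-P. Teo, *Weil–Petersson metric on the universal Teichmüller space*, Mem. Amer. Math. Soc. 183 (2006).
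- [Wan92] T. Wan, *Constant mean curvature surface, harmonic maps, and universal Teichmüller space*, J. Differential Geom. 35 (1992).
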